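\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Finite group actions on nonpositively curved manifolds\\ of dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finite group of diffeomorphisms of a closed nonpositively curved 3-manifold always has an invariant nonpositively curved metric, with no orientation hypothesis on the manifold or the action. In each dimension $n\ge4$ this fails for every nontrivial finite group, and the obstruction lies in the fundamental group. Thus the realization question of Schoen--Yau has a positive answer exactly in dimensions at most 3.
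\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study whether the symmetries of a closed nonpositively curved manifold can be made isometric without giving up the curvature condition. Schoen--Yau \cite[pg.\ 378]{SY} posed the problem in the following form.

\begin{qu}[Schoen--Yau]\label{q:main}
Suppose that the closed manifold $M$ admits a nonpositively curved metric and that $G<\Out(\pi_1M)$ is finite. Can the metric be chosen so that $G$ is the image of a finite group of isometries?
\end{qu}

The answer is yes for surfaces, by Kerckhoff \cite{Ker}. Farrell--Jones \cite{FJ} gave counterexamples built from exotic spheres, which have dimension at least 7. In dimension 3, Tshishiku--Zou \cite{TZ} recently gave a positive answer when $M$ is orientable and $G$ preserves the orientation, by finding invariant metrics for orientation-preserving actions. Our first result removes both hypotheses from their theorem.

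\begin{thm}[Invariant metrics in dimension 3]\label{thm:three}
Every finite group of diffeomorphisms of a closed nonpositively curved $3$-manifold preserves a nonpositively curved metric.
\end{thm}

Our second result shows that the remaining hypothesis, on the dimension, cannot be relaxed. This is so even for free actions, and even if one is allowed to change the action and the manifold.

\begin{thm}[Counterexamples in all higher dimensions]\label{thm:four}
Let $n\ge4$ and let $G$ be a nontrivial finite group. There is a closed, orientable, nonpositively curved $n$-manifold $M$ with a free, orientation-preserving, smooth action of $G$ such that
\begin{enumerate}
\item[(i)] the homomorphism $G\to\Out(\pi_1M)$ is injective, and
\item[(ii)] if $W$ is a closed nonpositively curved Riemannian manifold with an identification $\pi_1W\cong\pi_1M$, then no finite group of isometries of $W$ has image $G$ in $\Out(\pi_1M)$.
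\end{enumerate}
\end{thm}

In particular $G$ preserves no nonpositively curved metric on $M$. For $G=\Z/2\Z$, the quotient $M/G$ is a closed $n$-manifold that has a nonpositively curved double cover but is not homotopy equivalent to any closed nonpositively curved manifold.

Together with smooth Nielsen realization for 3-manifolds (Proposition \ref{prop:realize}), the two theorems settle Question \ref{q:main} in every dimension.

\begin{cor}[Geometric Nielsen realization]\label{cor:main}
Question \ref{q:main} has a positive answer for all closed $n$-manifolds $M$ and all finite $G<\Out(\pi_1M)$ if and only if $n\le3$.
\end{cor}

\subsection{Previous work related to Theorems \ref{thm:three} and \ref{thm:four}}

For geometric 3-manifolds, Theorem \ref{thm:three} is due to Meeks--Scott \cite{MS} and Dinkelbach--Leeb \cite{DL}. For free actions it says that nonpositive curvature descends through finite covers. On this see Leeb \cite{Leeb}, Zou \cite{Zou}, and Kapovich--Leeb \cite{KL96}, whose work also covers non-orientable quotients. Tshishiku--Zou \cite[Thm.\ 1.2]{TZ} treat all orientation-preserving actions. The new case is that of a non-free action on a non-geometric manifold with non-orientable quotient orbifold, for instance an action containing a reflection.

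The Farrell--Jones manifolds are homeomorphic to hyperbolic manifolds, on which all outer automorphisms are realized by isometries. So they do not have property (ii). Block--Weinberger \cite{BW} found failures of topological Nielsen realization for high-dimensional aspherical manifolds. We know of no earlier counterexample to Question \ref{q:main} in dimension 4. Davis--Januszkiewicz--Lafont \cite{DJL} and Stadler \cite{Sta} found other obstructions to smooth nonpositive curvature on aspherical 4-manifolds, but those persist in finite covers. The closest precedent for our method is due to Bridson \cite{Bri}. He used constraints that low dimension imposes on translation lengths to show that the least dimension of a CAT(0) space with a proper semisimple action can drop on passing to a subgroup of finite index.

\subsection{About the proofs}

Both proofs use the length $\ell(x)$ of a shortest loop in a free homotopy class $x$. In nonpositive curvature $\ell^2$ is a quadratic form on each abelian subgroup of the fundamental group, and these forms satisfy linear relations (Lemma \ref{lem:pairing}).

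\paragraph{Averaging in dimension 3.}
The linear relations survive when $\ell^2$ is averaged over $G$, and in dimension 3 they are the only obstruction to building a metric from prescribed forms on the JSJ tori. This strategy comes from \cite{Leeb,KL96,Zou,TZ}, and we use the cohomological form of Leeb's condition from \cite[Prop.\ 4.2]{TZ}. Unlike \cite{TZ}, we never pass to the quotient orbifold. We go up to a cover whose Seifert pieces are products, and on each of these we build the metric from a closed 1-form that is invariant up to sign. Harmonic forms on the tori make the gluing equivariant. Orientations play no role in these constructions, and graph manifolds need no separate treatment.

\paragraph{An inequality that cannot be averaged.}
In dimension 4, a surface group that commutes with a free group can be forced to preserve a totally geodesic plane. Its lengths then obey cut-and-paste inequalities of the form
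\[\ell(c)+\ell(c')\le\ell(a_1)+\ell(a_2),\]
and these are not convex conditions on $\ell^2$. By surgery on three tori in a product of surfaces, we build a 4-manifold $N$ in which $c$ and $c'$ are both homotopic to a curve $a_3$, while the linear relations force $2\ell(a_1)^2+2\ell(a_2)^2=3\ell(a_3)^2$. The two conditions are incompatible. In a suitable cover the lifts of $c$ and $c'$ are no longer homotopic, and we satisfy both conditions by making one much longer than the other.

\paragraph{Conventions.} Manifolds, actions and metrics are smooth, and curvature is sectional curvature. The manifolds in the statements above are connected. A metric on a compact manifold is \emph{collared} if a neighborhood of the boundary is isometric to the product of a flat manifold with an interval. This holds as soon as the boundary is totally geodesic and the metric is flat near it.

\section{Inner products and flat metrics on tori}\label{sec:tori}

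\subsection{The length pairing}

Let $W$ be a closed nonpositively curved manifold. For $x\in\pi_1W$, the number $\ell(x)$ is the translation length of $x$ on the universal cover. It is positive for $x\neq1$. For commuting $x,y$ set
\[\ip xy=\tfrac12\big(\ell(xy)^2-\ell(x)^2-\ell(y)^2\big).\]
This is symmetric and invariant under simultaneous conjugation, so any map from a torus $T$ to $W$ gives a pairing on $H_1(T)$. The next lemma is standard; compare \cite{Leeb,KL96}.

\begin{lem}\label{lem:pairing}
\begin{enumerate}
\item[(1)] On a finitely generated abelian subgroup $A<\pi_1W$, the pairing is the restriction of an inner product on $A\otimes\R$, and $\ip xx=\ell(x)^2$.
\item[(2)] For each $y$, the map $x\mapsto\ip xy$ is a homomorphism on the centralizer of $y$.
\item[(3)] Let $Q$ be a compact connected oriented surface with oriented boundary curves $q_1,\dots,q_k$, and let $y$ denote the circle factor of $Q\times S^1$. For any map $Q\times S^1\to W$ we have $\sum_j\ip{q_j}{y}=0$, where the $j$-th term is computed on the torus $q_j\times S^1$.
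\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the flat torus theorem \cite[II.7.1]{BH}, by which $A$ acts as a lattice of translations on a flat. For (2), assume $y\ne1$. The union of the axes of $y$ is a closed convex set $Y\times\R$. An element $x$ of the centralizer preserves it, acting by an isometry of $Y$ times a translation of $\R$ by some amount $\tau(x)$ \cite[II.6.8]{BH}. Then $\ell(x)^2=\ell_Y(x)^2+\tau(x)^2$, where $\ell_Y$ is the translation length on $Y$. Since $y$ acts trivially on $Y$, we get $\ip xy=\tau(x)\tau(y)$, which is additive in $x$. For (3), part (2) makes $\ip\cdot y$ a class in $H^1(Q\times S^1;\R)$, and $\sum q_j$ is null-homologous.
\end{proof}

\subsection{Flat metrics up to equivariant isotopy}

A flat metric on a torus $T$ identifies $H_1(T;\Z)$ with a Euclidean lattice. We call the resulting inner product on $H_1(T;\R)$ its \emph{Gram form}. For a circle, the Gram form records the squared length.

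\begin{lem}\label{lem:isotopy}
Let a finite group $K$ act on a finite disjoint union $\cT$ of $2$-tori. Let $(B_T)$ be a $K$-invariant family of inner products on the spaces $H_1(T;\R)$, where $T$ ranges over the components. Then $\cT$ has a $K$-invariant flat metric with Gram forms $B_T$. If $\nu_0,\nu_1$ are two such metrics, then there is a $K$-equivariant isotopy $\psi_s$, starting at the identity, with $\psi_1^*\nu_1=\nu_0$.
\end{lem}

\begin{proof}
Given any metric $\nu$ on $T$, let $\theta_\nu$ be the harmonic 1-form with values in $H_1(T;\R)$ whose integral over each cycle is the class of that cycle. It depends only on the conformal class of $\nu$, and it is parallel when $\nu$ is flat. By uniformization, it is therefore an isomorphism on every tangent space. Thus $B_T(\theta_\nu,\theta_\nu)$ is a flat metric with Gram form $B_T$, and it equals $\nu$ if $\nu$ is already such a metric. If $\nu$ is $K$-invariant, then $k^*\theta_\nu=k_*\circ\theta_\nu$ for $k\in K$, so $B_T(\theta_\nu,\theta_\nu)$ is $K$-invariant. This proves existence.

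Now let $\theta_s$ be the form associated with $(1-s)\nu_0+s\nu_1$. It depends smoothly on $s$ and its periods are constant. Hence $\partial_s\theta_s=du_s$ for a unique vector-valued function $u_s$ with $\nu_0$-mean zero on each component. By uniqueness $u_s\circ k=k_*\circ u_s$. So the vector field $\xi_s$ defined by $\theta_s(\xi_s)=-u_s$ is $K$-invariant. Its flow $\psi_s$ satisfies
\[\partial_s(\psi_s^*\theta_s)=\psi_s^*\big(du_s+d(\theta_s(\xi_s))\big)=0.\]
Therefore $\psi_1^*\theta_1=\theta_0$, and so $\psi_1^*\nu_1=\nu_0$.
\end{proof}

\section{Group actions and the JSJ decomposition}\label{sec:JSJ}

A \emph{hyperbolic piece} is a compact orientable 3-manifold with nonempty boundary whose interior has a complete hyperbolic metric of finite volume. A \emph{product piece} is a manifold $S\times S^1$, where $S$ is a compact orientable surface with $\partial S\ne\varnothing$ and $\chi(S)<0$.

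\begin{lem}\label{lem:cover}
A closed nonpositively curved $3$-manifold $M$ has a finite orientable cover $M'$, corresponding to a characteristic subgroup of $\pi_1M$, of one of the following types.
\begin{enumerate}
\item[(a)] $M'$ is $T^3$, or is hyperbolic, or is $S\times S^1$ with $S$ closed and $\chi(S)<0$.
\item[(b)] The JSJ decomposition of $M'$ is nontrivial and consists of hyperbolic pieces and product pieces.
\end{enumerate}
\end{lem}

\begin{proof}
First pass to an orientable cover. If it is geometric, then its geometry is $\EE^3$, $\HH^3$ or $\HH^2\times\R$ (see \cite{Ebe} and \cite[Ch.\ II.7]{BH}), so it has a finite cover of type (a) \cite{Sco}. Otherwise, by geometrization and \cite[Lem.\ 2.1]{KL98}, it has a finite cover of type (b); see also \cite{AFW}. Both types are inherited by finite covers, and every finite-index subgroup of $\pi_1M$ contains a characteristic one of finite index.
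\end{proof}

We use the following known results. None of them requires the action to preserve orientation.

\begin{thm}[Meeks--Scott, Dinkelbach--Leeb]\label{thm:known}
Let a finite group $K$ act smoothly on a $3$-manifold $V$.
\begin{enumerate}
\item[(1)] If $V$ is closed of type (a), then $K$ preserves a metric modeled on $\EE^3$, $\HH^3$ or $\HH^2\times\R$.
\item[(2)] If $V$ is closed of type (b), then the union of the JSJ tori can be chosen $K$-invariant.
\item[(3)] If $V$ is a product piece, then $K$ preserves a fibration by circles isotopic to the product fibration.
\item[(4)] If $V$ is a hyperbolic piece, then the action is smoothly conjugate to the restriction of an isometric action on $\Int V$ to a compact submanifold obtained by truncating the cusps.
\end{enumerate}
\end{thm}

Part (1) is \cite[Thm.\ 2.1]{MS} and \cite[Thm.\ H]{DL}. For (2) see \cite[Thms.\ 8.1 and 8.6]{MS}. Part (3) is \cite[Thm.\ 2.2]{MS}, together with the uniqueness of the Seifert fibration of a product piece up to isotopy. Part (4) is the extension of Theorem H to cusped manifolds that is proved in \cite{DL}.

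\section{Equivariant extension of flat boundary-metrics}\label{sec:extend}

In this section a finite group $K$ acts, not necessarily faithfully, on a compact connected manifold $V$. We are given a $K$-invariant family of inner products $B_T$ on $H_1(T;\R)$, one for each component $T$ of $\partial V$. We call the family \emph{realizable} if $V$ has a $K$-invariant, collared, nonpositively curved metric whose boundary has Gram forms $B_T$.

\subsection{Hyperbolic pieces and surfaces}

The following is an equivariant form of Leeb's cusp construction \cite[Prop.\ 2.3]{Leeb}; compare \cite[Prop.\ 4.1]{TZ}.

\begin{prop}\label{prop:hyp}
If $V$ is a hyperbolic piece, or an orientable surface with $\partial V\neq\varnothing$ and $\chi(V)<0$, then every invariant family is realizable.
\end{prop}

\begin{proof}
We first identify $V$ equivariantly with a truncation of a finite-volume hyperbolic manifold on which $K$ acts isometrically. In dimension 3 this is Theorem \ref{thm:known}(4). In dimension 2, cap off $V$ equivariantly by disks, choose an invariant conformal structure, and take the complete hyperbolic metric on the complement of the centers. The caps are invariant tubular neighborhoods of the centers, and so are small horodisks with the centers added. Uniqueness of such neighborhoods \cite[Ch.\ VI]{Bre} gives the identification.

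The union of the cusps is $\partial V\times[0,\infty)$ with metric $dt^2+e^{-2t}\nu_0$, and $K$ acts on it through the first factor. Let $\nu_1$ be the unique $\nu_0$-parallel metric on $\partial V$ with Gram forms $B_T$. It is $K$-invariant. Fix a smooth function $\eta:\R\to[0,1]$ that is $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$. For $L>0$, replace the cusp metric by the invariant metric
\[dt^2+e^{-2t}\big((1-\eta(t/L))\,\nu_0+\eta(t/L)\,\nu_1\big).\]
In dimension 3, local linear coordinates diagonalizing $\nu_0$ and $\nu_1$ put this in the form $dt^2+a(t)^2dx^2+b(t)^2dy^2$. The curvature operator of such a metric is diagonal, and the coordinate planes have curvatures
\[-a''/a,\qquad -b''/b,\qquad -a'b'/ab.\]
These tend uniformly to $-1$ as $L\to\infty$. In dimension 2 only the first occurs. Fix $L$ so that the curvature is negative.

For $t\ge L$ the metric is $dt^2+e^{-2t}\nu_1$. Here replace $e^{-t}$ by a positive convex function that agrees with it near $L$ and equals a constant $c$ for large $t$. By the same formulas the curvature is nonpositive. Now truncate at a large value of $t$ and multiply the metric by $c^{-2}$. Reparametrizing $t$ identifies the result equivariantly with $V$.
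\end{proof}

\subsection{Product pieces}

\begin{prop}\label{prop:product}
Let $V$ be a product piece with fiber class $f$, and define $\epsilon:K\to\{\pm1\}$ by $k_*f=\epsilon(k)f$. Suppose that a class $\beta\in H^1(V;\R)$ satisfies $k^*\beta=\epsilon(k)\beta$ for all $k\in K$ and restricts to $B_T(\cdot,f)$ on each boundary torus $T$. Then the family $(B_T)$ is realizable.
\end{prop}

\begin{proof}
By Theorem \ref{thm:known}(3) we may assume that $K$ preserves the fibration $p:V\to S$. Then $K$ acts on $S$. Parametrize the oriented fibers with period 1 and with constant speed in some $K$-invariant metric. This gives a free circle action whose generator $\xi$ satisfies $k_*\xi=\epsilon(k)\xi$.

Put $\lambda^2=\beta(f)$, so that $\lambda^2=B_T(f,f)>0$ for every $T$. Choose a closed 1-form representing $\beta/\lambda^2$ and average it over the circle to get $\omega_0$. Set
\[\omega=\frac1{|K|}\sum_{k\in K}\epsilon(k)\,k^*\omega_0.\]
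This form is closed and circle-invariant, represents $\beta/\lambda^2$, and satisfies $k^*\omega=\epsilon(k)\omega$. The function $\omega(\xi)$ is constant on each fiber and has integral 1 there, so $\omega(\xi)=1$.

For each $T$, complete $f$ to a basis $b,f$ of $H_1(T;\Z)$ and define $L_T>0$ by
\[L_T^2=B_T(b,b)-B_T(b,f)^2/\lambda^2.\]
This does not depend on $b$, so the family $(L_T)$ is $K$-invariant. By Proposition \ref{prop:hyp}, $S$ has an invariant, collared, nonpositively curved metric $h$ with boundary lengths $L_T$. Consider the $K$-invariant metric
\[p^*h+\lambda^2\omega^2\]
on $V$. Since $\omega$ is locally exact, this metric is locally isometric to $(S,h)\times\R$. Hence it is nonpositively curved and collared. On the pairs $(f,f)$, $(b,f)$, $(b,b)$, the Gram form of $T$ takes the values $\lambda^2$, $\beta(b)$, and $L_T^2+\beta(b)^2/\lambda^2$. So it equals $B_T$.
\end{proof}

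\section{Proof of Theorem \ref{thm:three}}

Let $G$ act on $M$, and let $M'$ be the cover from Lemma \ref{lem:cover}. Every element of $G$ lifts to $M'$, and the set of all lifts is a finite group containing the deck group. A metric invariant under this group descends to a $G$-invariant metric on $M$. So we may assume $M=M'$. Type (a) is covered by Theorem \ref{thm:known}(1).

Suppose that $M$ has type (b). Let $\cT$ be a $G$-invariant union of JSJ tori, and let $M|\cT$ be the compact manifold obtained by cutting along $\cT$. Fix a nonpositively curved metric $\mu$ on $M$, and for commuting $x,y\in\pi_1M$ set
\[B(x,y)=\frac1{|G|}\sum_{g\in G}\ip xy_{g^*\mu}.\]
By Lemma \ref{lem:pairing}(1), this gives a $G$-invariant family of inner products $B_T$ for the tori $T\subset\cT$. Let $V$ be a product piece with fiber class $f$. As $f$ is central in $\pi_1V$, Lemma \ref{lem:pairing}(2) shows that $\beta=B(\cdot,f)$ is a class in $H^1(V;\R)$. If $k\in G$ stabilizes $V$, then
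\[\beta(k_*x)=B(x,k_*^{-1}f)=\epsilon(k)\beta(x).\]
So Proposition \ref{prop:hyp} or \ref{prop:product} applies to every piece and its stabilizer. Apply it to one piece in each $G$-orbit and transport the result by $G$. We get a $G$-invariant, collared, nonpositively curved metric on $M|\cT$ with boundary Gram forms $B_T$.

It remains to glue. By Lemma \ref{lem:isotopy}, $\cT$ has a $G$-invariant flat metric $\nu$ with Gram forms $B_T$. Write $\nu$ also for its pullback to $\partial(M|\cT)$. The same lemma gives an equivariant isotopy of $\partial(M|\cT)$ carrying our boundary metric to $\nu$. Spreading this isotopy over an invariant collar and pulling back, we may assume that the boundary metric is $\nu$.

An invariant tubular neighborhood of $\cT$ in $M$ determines an invariant collar of $\partial(M|\cT)$. By uniqueness of invariant collars, we may pull back by an equivariant diffeomorphism fixing the boundary so that, near the boundary, the metric is $\nu+dt^2$ in this collar. It now descends to a smooth, $G$-invariant, nonpositively curved metric on $M$. \qed

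\section{Proof of Theorem \ref{thm:four}}\label{sec:four}

Fix a nontrivial finite group $G$. We construct a closed 4-manifold $N$ and a regular $G$-cover $M$, and we show that $M$ is nonpositively curved while $N$ is not. Higher dimensions are treated in Section \ref{sec:all}.

\subsection{The manifold and its cover}

Let $a_1,a_2$ be two distinct great circles in $S^2$. They cut each other into four arcs, and they cut $S^2$ into four lunes, which we number $1,2,3,4$ in cyclic order. Each arc borders exactly one of the lunes 1 and 3. Remove an open disk from the interior of each lune to get a four-holed sphere $Z$. Join hole 1 to hole 3 by a tube, and hole 2 to hole 4 by a second tube, to obtain a closed oriented surface $\Sigma$ of genus 2. Let $a_3$ be the core of the first tube. Orient the curves $a_i$ and choose annular neighborhoods $A_i=a_i\times[-1,1]$.

Let $\Theta$ be a closed oriented surface of genus 3 with a standard system of curves $s_i,t_i$ for $i=1,2,3$. Thus $s_i$ crosses $t_i$ once and there are no other intersections. Choose disjoint annular neighborhoods $C_i=t_i\times[-1,1]$ such that $s_i$ meets $C_i$ in an arc $\{*\}\times[-1,1]$ and misses the other two. Then $\Theta_0=\Theta\setminus\bigcup\Int C_i$ is a six-holed sphere.

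The subsets $A_i\times C_i=a_i\times t_i\times[-1,1]^2$ of $\Sigma\times\Theta$ are disjoint. Let $D$ be a closed disk in the interior of $[-1,1]^2$ and put
\[N_0=(\Sigma\times\Theta)\setminus\bigcup_{i}\,(a_i\times t_i\times\Int D).\]
Its boundary consists of three 3-tori. The first homology of the $i$-th torus has basis $a_i,m_i,t_i$, where $m_i=\partial D$ is oriented so that this basis gives the boundary orientation.

Let $P$ be an oriented surface of genus $|G|$ with three boundary curves $p_1,p_2,p_3$, and let $u,v$ be the circle factors of $T^2$. Define $N$ by gluing $P\times T^2$ to $N_0$ along the linear maps
\begin{equation}\label{eq:glue}
p_i=a_i,\qquad u=m_i+w_ia_i,\qquad v=t_i,\qquad\text{where }(w_1,w_2,w_3)=(2,2,-3).
\end{equation}
All three maps have determinant 1, so $N$ is a closed orientable 4-manifold. It contains $\Sigma\times\Theta_0$.

To define the cover, fix $\sigma\ne1$ in $G$. Take a copy $Z_g$ of $Z$ for each $g\in G$. Join hole 3 of $Z_g$ to hole 1 of $Z_{g\sigma}$ by a tube, and join holes 2 and 4 of $Z_g$ by a tube. The result is a principal $G$-bundle $\Sigma'\to\Sigma$, possibly disconnected, which is trivial over each $a_i$. Let $a_{1,g},a_{2,g}$ be the lifts of $a_1,a_2$ in $Z_g$, and let $a_{3,g}$ be the core of the tube at hole 1 of $Z_g$. Let $M_0$ be the preimage of $N_0$ in $\Sigma'\times\Theta$.

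Sending one generator from each handle of $P$ to an element of $G$, and all other standard generators to 1, we obtain a surjection $\pi_1P\to G$ that kills the $p_i$. Let $P'\to P$ be the corresponding connected cover. The $G$-bundles $M_0\to N_0$ and $P'\times T^2\to P\times T^2$ are both trivial over the boundary. So they glue to a connected regular $G$-cover $M\to N$. Let $p_{i,g}$ be the boundary curve of $P'$ that is glued to $a_{i,g}$.

\subsection{A nonpositively curved metric on the cover}

A flat cone point of angle $2\pi\kappa>2\pi$ on a surface can be smoothed inside an arbitrarily small disk so that the curvature is nonpositive. Indeed, replace $dr^2+(\kappa r)^2d\theta^2$ by $dr^2+\rho(r)^2d\theta^2$ for $r\ge-\delta$, where $\delta>0$ is small and $\rho$ is obtained from $\max(r+\delta,\kappa r)$ by convexly rounding the corner.

\begin{lem}\label{lem:surface}
The surface $\Sigma'$ has a nonpositively curved metric in which each $a_{i,g}$ is the core of a flat cylinder of width $1/2$, and in which the lengths $\ell_{i,g}$ of these curves satisfy
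\begin{equation}\label{eq:balance}
\sum_{i,g}w_i\,\ell_{i,g}^2=0.
\end{equation}
For fixed $i$ the cylinders are disjoint.
\end{lem}

\begin{proof}
Let $x_g$, $g\in G$, be positive numbers. The surface $Z_g$ is a regular neighborhood of $a_{1,g}\cup a_{2,g}$. Build it from two unit squares, one at each crossing, and four rectangles of width 1, one along each arc. Give length $x_g$ to the two rectangles bordering hole 1, and length $x_{g\sigma}$ to the two bordering hole 3. Holes 1 and 3 then have perimeters $2x_g$ and $2x_{g\sigma}$, while holes 2 and 4 both have perimeter $x_g+x_{g\sigma}$. So each tube joins two holes of equal perimeter, and we make it a flat cylinder of height 1.

The resulting metric is flat except at the corners of the squares, where the cone angle is $5\pi/2$. Smooth these points within radius $1/8$. The required cylinders are unaffected, and
\[\ell_{1,g}=\ell_{2,g}=x_g+x_{g\sigma}+2,\qquad \ell_{3,g}=2x_g.\]
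Thus \eqref{eq:balance} says that $\sum_g(x_g+x_{g\sigma}+2)^2=3\sum_gx_g^2$. Take $x_g=1$ for $g\ne1$, and write $x$ for the remaining parameter. Since $\sigma\neq1$, the equation becomes
\[2(x+3)^2+16(|G|-2)=3x^2+3(|G|-1),\]
which holds for $x=6+\sqrt{25+13|G|}$.
\end{proof}

\begin{prop}\label{prop:cover-npc}
The manifold $M$ has a nonpositively curved metric in which $\Sigma'\times\Theta_0$ has totally geodesic boundary.
\end{prop}

\begin{proof}
Give $\Sigma'$ the metric of Lemma \ref{lem:surface}. Choose $\lambda>3\max\ell_{i,g}$ and put
\[r_{i,g}=\big(\lambda^2-w_i^2\ell_{i,g}^2\big)^{1/2}.\]
By Proposition \ref{prop:hyp}, $\Theta_0$ has a collared nonpositively curved metric with all boundary lengths 1. Extend it to $\Theta$ by making each $C_i$ a flat cylinder of height $2\lambda$. In the product metric on $\Sigma'\times\Theta$, the tori $a_{i,g}\times t_i$ have disjoint neighborhoods isometric to
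\[a_{i,g}\times t_i\times R,\qquad R=[-\tfrac14,\tfrac14]\times[-\lambda,\lambda].\]

Slit $R$ along the vertical segment of length $r_{i,g}/2$ centered at the origin. Attach one end of a flat cylinder of circumference $r_{i,g}$ and height 1 along the slit. This creates two cone points of angle $3\pi$, which we smooth within radius $1/8$. The result is a rectangle with an open disk removed. Its metric is nonpositively curved, unchanged near $\partial R$, and collared at the new boundary circle. Substituting it for $R$ in each of the neighborhoods gives a collared nonpositively curved metric on $M_0$. On the boundary, the classes $a_{i,g},m_i,t_i$ are orthogonal, with lengths $\ell_{i,g},r_{i,g},1$. In the basis \eqref{eq:glue}, the class $v$ is therefore a unit vector orthogonal to $p_{i,g}$ and $u$, and
\begin{equation}\label{eq:gram}
\ip uu=\lambda^2,\qquad\ip{p_{i,g}}u=w_i\ell_{i,g}^2,\qquad\ip{p_{i,g}}{p_{i,g}}=\ell_{i,g}^2.
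\end{equation}

Since $P'$ is connected, the only relation among the classes $p_{i,g}$ in $H_1(P';\R)$ is that their sum is zero. So by \eqref{eq:balance} there is $\beta\in H^1(P'\times u;\R)$ with $\beta(u)=\lambda^2$ and $\beta(p_{i,g})=w_i\ell_{i,g}^2$. Proposition \ref{prop:product}, with $K$ trivial, gives a collared nonpositively curved metric on $P'\times u$ with boundary Gram forms \eqref{eq:gram}. Take its product with a circle $v$ of length 1.

The gluing maps now preserve Gram forms, so they are homotopic to isometries. Homotopic diffeomorphisms of $T^3$ are isotopic \cite{Wal}, so gluing by these isometries again yields $M$. The metric is smooth because both sides are collared. It is the product metric on $\Sigma'\times\Theta_0$, whose boundary is thus totally geodesic.
\end{proof}

In particular $N$ is aspherical and $\Gamma=\pi_1N$ is torsion-free. Put $\Pi=\pi_1\Sigma$ and $F=\pi_1\Theta_0$, a free group of rank 5.

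\begin{lem}\label{lem:centralizer}
The inclusion $\Sigma\times\Theta_0\subset N$ embeds $\Pi\times F$ in $\Gamma$. The centralizer of $F$ in $\Gamma$ is $\Pi$, and the centralizer of $\pi_1M$ in $\Gamma$ is trivial.
\end{lem}

\begin{proof}
Each component of $\Sigma'\times\Theta_0$ is locally convex in $M$, hence $\pi_1$-injective \cite[II.4.14]{BH}. So $\Pi\times F\to\Gamma$ is injective on a subgroup of finite index. Since $\Pi\times F$ is torsion-free, it is injective.

It follows that the components of $\Sigma\times\partial\Theta_0$ are $\pi_1$-injective, so they split $\Gamma$ as a graph of groups. The group $\Pi\times F$ is the stabilizer of a vertex of the Bass--Serre tree. The edges at this vertex have stabilizers $\Pi\times C$, where $C<F$ is a peripheral cyclic subgroup. So $F$ fixes none of these edges, and hence it fixes no other vertex. The centralizer of $F$ therefore lies in $\Pi\times F$, and so it equals $\Pi$.

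Finally, $\pi_1M$ contains $F$ and a finite-index subgroup of $\Pi$. An element commuting with $F$ lies in $\Pi$, and finite-index subgroups of $\Pi$ have trivial centralizer in $\Pi$.
\end{proof}

\subsection{The obstruction on the quotient}

\begin{prop}\label{prop:no}
No closed nonpositively curved manifold has fundamental group $\Gamma$.
\end{prop}

Suppose that $W$ is such a manifold. Then there is a homotopy equivalence $N\to W$, so $\dim W=4$. We use it to assign lengths and pairings to loops in $N$. The curve $a_i$ on $\partial N_0$ is freely homotopic to the curve $a_i\times\{*\}$ in $\Sigma\times\Theta_0$, as one sees by sliding it across $[-1,1]^2\setminus\Int D$. Write $\ell_i>0$ for its length. We derive two incompatible conditions on these numbers.

\begin{lem}\label{lem:relation}
We have $2\ell_1^2+2\ell_2^2=3\ell_3^2$.
\end{lem}

\begin{proof}
We first show that $\ip{m_i}{a_i}=0$. The 3-manifold $(\Sigma\times s_i)\cap N_0$ is the union of
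\[(\Sigma\setminus\Int A_i)\times s_i\qquad\text{and}\qquad a_i\times Q_i,\]
where $Q_i=([-1,1]\times s_i)\setminus\Int D$ is a pair of pants. These two parts meet along the tori $a_i\times\{\pm1\}\times s_i$, whose pairings we denote by $\ip\cdot\cdot_\pm$. Lemma \ref{lem:pairing}(3), applied to the first part with circle factor $s_i$, gives $\ip{a_i}{s_i}_+=\ip{a_i}{s_i}_-$. Applied to the second part with circle factor $a_i$, it gives
\[\pm\ip{m_i}{a_i}=\ip{s_i}{a_i}_+-\ip{s_i}{a_i}_-=0.\]
Now apply it to $P\times u$. By \eqref{eq:glue},
\[0=\sum_i\ip{p_i}u=\sum_i\ip{a_i}{m_i+w_ia_i}=\sum_iw_i\ell_i^2.\qedhere\]
\end{proof}

The next lemma is where the dimension of $W$ enters. It is in the spirit of the splitting theorem of Schroeder \cite{Sch}; we give a direct proof.

\begin{lem}\label{lem:plane}
The group $\Pi$ acts cocompactly on a complete totally geodesic surface $Y$ in the universal cover $X$ of $W$.
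\end{lem}

\begin{proof}
Let $x_1,\dots,x_5$ generate $F$. For large $r$, the set
\[X_r=\{z\in X: d(z,x_jz)\le r\text{ for all }j\}\]
is nonempty, closed, convex and $\Pi$-invariant. We claim that $\Pi$ acts cocompactly on it. Let $\Omega\subset X$ be compact with $\Gamma\Omega=X$. If $z\in X_r$ and $\gamma z\in\Omega$, then each $\gamma x_j\gamma^{-1}$ moves a point of $\Omega$ by at most $r$. This leaves finitely many possibilities for the tuple $(\gamma x_j\gamma^{-1})_j$, and by Lemma \ref{lem:centralizer} the tuple determines the coset $\gamma\Pi$. So $X_r$ is covered by finitely many sets $\Pi\gamma^{-1}\Omega$, which proves the claim.

By cocompactness and Zorn's lemma, $X_r$ contains a minimal nonempty closed convex $\Pi$-invariant set $Y$. For $x\in F$, the function $d(\cdot,xY)$ is convex and $\Pi$-invariant. By minimality each of its nonempty sublevel sets in $Y$ is all of $Y$. So it is constant on $Y$, with value $\delta(x)=d(Y,xY)$.

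Only finitely many $x\in F$ have $\delta(x)\le1$, because $\Pi\times F$ acts properly on $X$ and $\Pi$ acts cocompactly on $Y$. If $\delta(x)=0$, then $Y\subset xY$, so $\delta(x^k)=0$ for all $k\ge1$, and hence $x=1$. Thus there is $\varepsilon>0$ with $\delta(x)\ge\varepsilon$ for all $x\ne1$. Also $\delta(x)\le r|x|$, where $|x|$ is the word length.

The closed convex set $Y$ is a topological manifold, possibly with boundary, whose interior is smooth and totally geodesic \cite[Thm.\ 1.6]{CG}. Fix a point $y$ in this interior, and let $y_x$ be the point of $xY$ nearest to $y$. The segment from $y$ to $y_x$ realizes the distance between $Y$ and $xY$, so it is orthogonal to $Y$. Suppose $\dim Y\ge3$. Since $\dim X=4$, all the points $y_x$ then lie on a single geodesic through $y$. They satisfy
\[d(y,y_x)\le r|x|,\qquad d(y_x,y_{x'})\ge\delta(x^{-1}x')\ge\varepsilon\quad\text{for }x\ne x'.\]
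This forces $F$ to have linear growth, which is false.

So $Y/\Pi$ is a compact aspherical manifold of dimension at most 2 with fundamental group $\Pi$. Since $H_2(\Pi;\Z)\neq0$, it is a closed surface.
\end{proof}

\begin{lem}\label{lem:inequality}
We have $2\ell_3\le\ell_1+\ell_2$.
\end{lem}

\begin{proof}
Identify $Y/\Pi$ with $\Sigma$ by a diffeomorphism inducing the identity on $\Pi$. The nearest-point projection $X\to Y$ is $\Pi$-equivariant and does not increase distances. So $\ell_i$ is the length of a shortest representative of $a_i$ in the resulting metric on $\Sigma$.

Shortest representatives of $a_1$ and $a_2$ are simple and in minimal position \cite{FHS}. The curves $a_1,a_2$ themselves are in minimal position, since their complement consists of two annuli and so contains no bigon. Hence an isotopy of $\Sigma$ carries $a_1$ and $a_2$ simultaneously onto their shortest representatives \cite[Lem.\ 2.9]{FM}. The boundaries of lunes 1 and 3 together use each of the four arcs of $a_1\cup a_2$ exactly once. Their images under the isotopy are thus two loops of total length $\ell_1+\ell_2$. Up to orientation, each is freely homotopic to $a_3$.
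\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:no}]
By Lemmas \ref{lem:inequality} and \ref{lem:relation},
\[4\ell_3^2\le(\ell_1+\ell_2)^2\le2\ell_1^2+2\ell_2^2=3\ell_3^2.\]
This contradicts $\ell_3>0$.
\end{proof}

\subsection{Outer automorphisms and higher dimensions}\label{sec:all}

Let $k=n-4\ge0$ and $\pi=\pi_1M$. We show that $M\times T^k$, with $G$ acting by deck transformations on the first factor, satisfies Theorem \ref{thm:four}. It is nonpositively curved by Proposition \ref{prop:cover-npc}. The action is free, and it preserves orientation because $N$ is orientable. By Lemma \ref{lem:centralizer}, conjugation embeds $\Gamma$ in $\Aut(\pi)$. So $G=\Gamma/\pi$ embeds in $\Out(\pi\times\Z^k)$, which is (i).

For (ii), suppose that $W$ is closed and nonpositively curved with $\pi_1W=\pi\times\Z^k$, and that a finite group $H<\Isom(W)$ has image $G$. Let $\Delta$ be the group of all lifts of elements of $H$ to the universal cover $X$. It acts properly and cocompactly. Each element of $\Delta$ acts on $\pi\times\Z^k$ by an element of $\Gamma<\Aut(\pi)$ on the first factor and by the identity on the second. So $\Z^k$ is central in $\Delta$, and we obtain a surjection $\Delta/\Z^k\to\Gamma$. This map is injective on the finite-index subgroup $\pi$, so its kernel $K$ is finite.

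The displacement functions of elements of $\Z^k$ are convex and $\Delta$-invariant, hence bounded, hence constant. By the flat torus theorem \cite[II.7.1]{BH}, $X$ splits as $X'\times\R^k$, and $\Delta/\Z^k$ acts properly and cocompactly by isometries on the Hadamard manifold $X'$. The fixed set of the finite normal subgroup $K$ in $X'$ is a nonempty, complete, totally geodesic submanifold, so it is again a Hadamard manifold. The torsion-free group $\Gamma$ acts on it properly and cocompactly. This contradicts Proposition \ref{prop:no} and completes the proof of Theorem \ref{thm:four}. \qed

\section{Proof of Corollary \ref{cor:main}}

We need to realize outer automorphisms of 3-manifold groups by finite groups of diffeomorphisms. This goes back to Zimmermann \cite{Zim} and Zieschang--Zimmermann \cite{ZZ}, and we claim no novelty for it. We include a proof to make clear that no orientation hypothesis is needed.

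\begin{prop}\label{prop:realize}
If $M$ is a closed nonpositively curved $3$-manifold, then every finite $G<\Out(\pi_1M)$ is the image of a finite group of diffeomorphisms of $M$.
\end{prop}

We use the following fact. Let $\Lambda$ be a normal subgroup of finite index in $\Delta$, and let $E$ be a real representation of $\Delta/\Lambda$. Then restriction is an isomorphism $H^1(\Delta;E)\cong\Hom(\Lambda,E)^\Delta$ \cite[\S III.10]{Bro}. In other words:
\begin{itemize}
\item[$(*)$] Every $\Delta$-equivariant homomorphism $\Lambda\to E$, viewed as an action by translations, extends to an affine action of $\Delta$ on $E$ with the given linear part. The extension is unique up to conjugation by a translation.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:realize}]
Write $\pi=\pi_1M$.

\paragraph{Step 1: an extension of $\pi$.}
The center $Z$ of $\pi$ is free abelian of finite rank. Let $Z^+=\frac1{|G|}Z\subset Z\otimes\mathbb Q$, and let $\pi^+$ be the central product of $\pi$ and $Z^+$ over $Z$. Automorphisms of $\pi$ extend canonically to $\pi^+$, so we get a homomorphism $G\to\Out(\pi^+)$. The obstruction to realizing it by a group extension lies in $H^3(G;Z^+)$ \cite[\S IV.6]{Bro}, and it is the image of the corresponding class in $H^3(G;Z)$. Under the isomorphism $Z^+\cong Z$, the inclusion of $Z$ becomes multiplication by $|G|$. So this image is zero. The resulting extension $\Gamma$ contains $\pi$ as a normal subgroup of finite index, and its image in $\Out(\pi)$ is $G$.

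It suffices to find a smooth, proper, cocompact action of $\Gamma$ on a contractible 3-manifold $X$ without boundary. Indeed, $X/\pi$ is then a closed aspherical manifold with fundamental group $\pi$. Every homotopy equivalence between closed aspherical 3-manifolds is homotopic to a diffeomorphism; see \cite[\S2.1]{AFW}, and \cite{Heil} for the non-orientable case. So $\Gamma/\pi$ acts on $M$ and induces $G$.

Let $\pi'<\pi$ be the fundamental group of the cover $M'$ in Lemma \ref{lem:cover}. It is normal in $\Gamma$. If $M'=T^3$, apply $(*)$ with $X=\pi'\otimes\R$.

\paragraph{Step 2: geometric pieces.}
Let $V$ be a hyperbolic piece, a product piece, or a closed manifold of type (a) other than $T^3$. Let $\Delta$ contain $\pi_1V$ as a normal subgroup of finite index, and suppose that $\Delta$ permutes the peripheral subgroups. We claim that $\Delta$ acts properly, cocompactly and isometrically on a contractible 3-manifold whose boundary components are flat planes, one for each peripheral subgroup, on which that subgroup acts as a lattice of translations.

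If $V$ is hyperbolic, use Mostow--Prasad rigidity and remove an invariant family of horoballs from $\HH^3$. If $V=S\times S^1$, then the center $\langle f\rangle$ of $\pi_1V$ is normal in $\Delta$, and $\Delta$ induces a finite group of mapping classes of $S$, possibly reversing orientation. By Kerckhoff's theorem \cite{Ker}, this group is realized by isometries of a hyperbolic metric with geodesic boundary. So $\Delta$ acts isometrically on the universal cover $\widetilde S$. Next, average the projection $\pi_1V\to\langle f\rangle$ over $\Delta/\pi_1V$. This gives an equivariant homomorphism from $\pi_1V$ to the line $E=\langle f\rangle\otimes\R$ that sends $f$ to $f$. By $(*)$ it extends to an isometric action of $\Delta$ on $E$. The action on $\widetilde S\times E$ proves the claim. This finishes type (a).

\paragraph{Step 3: assembling the pieces.}
Let $M'$ have type (b). Every automorphism of $\pi'$ preserves the JSJ splitting, by \cite{Wal} and the uniqueness of the JSJ decomposition. The vertices and edges of the Bass--Serre tree are determined by their stabilizers in $\pi'$. So $\Gamma$ acts on this tree by conjugation.

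Step 2 gives each vertex $v$ a manifold $X_v$ with an action of $\Gamma_v$. For each edge $e$, its setwise stabilizer $\Gamma_e$ acts affinely on the plane $E_e=\pi'_e\otimes\R$ by $(*)$, and hence on $E_e\times e$. If $v$ is an endpoint of $e$, then $\Gamma_v\cap\Gamma_e$ acts affinely both on $E_e\times\{v\}$ and on the corresponding boundary plane of $X_v$. In both actions $\pi'_e$ is a lattice of translations. By the uniqueness in $(*)$, there is an equivariant affine isomorphism between the two planes.

Make each of these choices once in each $\Gamma$-orbit, transport them by $\Gamma$, and glue using invariant collars. The resulting 3-manifold $X$ is a tree of contractible spaces, so it is contractible. The action of $\Gamma$ is smooth. It is proper and cocompact because the action of $\pi'$ is.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $n\ge4$ the answer is negative by Theorem \ref{thm:four}. For $n=3$ it is positive by Proposition \ref{prop:realize} and Theorem \ref{thm:three}. For surfaces of negative Euler characteristic it is Kerckhoff's theorem \cite{Ker}. For the circle, the torus and the Klein bottle, Step 1 and $(*)$ realize $G$ by a finite group of affine maps, and such a group preserves a flat metric.
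\end{proof}

\end{document}
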